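# A Constant-Factor Approximation for Non-Preemptive Machine Minimization

Claude

*Autonomous unpublished manuscript*

**Abstract.** Machine minimization asks for a non-preemptive schedule of $n$ jobs, each between its release time and its deadline, on as few identical machines as possible. We give a deterministic polynomial-time $O(1)$-approximation. The best previous ratio was $O((\log n/\log\log n)^{1/3})$. The algorithm builds on the slot-and-matching method that Armbruster, Grandoni, Tinguely and Wiese introduced for throughput maximization.

## 1. Introduction

Each job $j$ has an integer release time $r_j$, deadline $d_j$ and processing time $p_j$, with $1\le p_j\le d_j-r_j$. It must run without interruption inside its *window* $W_j=[r_j,d_j)$. Let OPT be the least number of identical machines on which all jobs can be scheduled.

**Previous results.** Randomized rounding [RT87] gives ratio $O(\log n/\log\log n)$. Chuzhoy, Guha, Khanna and Naor [CGKN04] showed that this is tight for the natural linear program. They also gave an algorithm using $O(\mathrm{OPT}^2)$ machines, which leads to ratio $O(\sqrt{\log n/\log\log n})$.

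Chuzhoy and Codenotti [CC09] announced a constant ratio but later withdrew the result [CC13], and the question remained open (see, e.g., [DMPY14]). Mohammadi and Salavatipour [MS26] made progress for restricted processing times. The best general ratio we know of is the recent $O((\log n/\log\log n)^{1/3})$ of [Cub26]. Better guarantees are known when the algorithm is given faster machines [BCK+07, ILMT15].

**Theorem 1.** *There is an absolute constant $C$ and a deterministic algorithm, running in time polynomial in the binary input length, that schedules all jobs on at most $C\cdot\mathrm{OPT}$ machines.*

Deciding whether $\mathrm{OPT}=1$ is NP-hard [GJ77], so no ratio below 2 is possible unless P = NP. Theorem 1 therefore determines the approximability of the problem up to a constant. It also separates the problem from its discrete variant, in which each job has an explicit list of allowed intervals. That variant is $\Omega(\log\log n)$-hard to approximate unless $\mathrm{NP}\subseteq\mathrm{DTIME}(n^{O(\log\log\log n)})$ [CN04]. We have not optimized $C$ or the exponent of the running time, and both are large.

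**Approach and credit.** Armbruster, Grandoni, Tinguely and Wiese [AGTW26] treat the intervals of a tentative solution as anonymous *slots*. A slot created by one job may be given to another, and bipartite matching decides who runs where. We use this idea twice.

- For jobs that are short relative to their windows, we construct slots on $O(\mathrm{OPT})$ machines, allowing a slot to lie just outside its owner's window. Such slots are passed on to other jobs. The jobs left without a slot form a sparse instance (Sections 3 and 6).
- For the other jobs, a dynamic program guesses only a rounded multiset of slots and checks it by matching. Forgetting which job uses which slot makes the state space polynomial (Section 7).

Two new tools combine the partial solutions: an additive rounding theorem (Section 4) and a gluing lemma (Section 5).

The recursive linear program in Lemma 3 is essentially that of [CC09], which builds on [CGKN04]. The error identified in [CC13] was the assumption that a solution for a long interval restricts to a solution of the tighter program for a subinterval. We make no such assumption. We also use the folklore one-third shift of grids, geometric grouping in the style of [KK82], and the following result.

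**Assignment rounding [LST90].** *Suppose jobs of sizes $p_j$ are fractionally assigned to bins in which they are allowed, and bin $B$ receives volume at most $v_B$. Then one can find in polynomial time an integral assignment to allowed bins in which $B$ receives at most $v_B+\max\{p_j: j\text{ is allowed in }B\}$.*

## 2. Preliminaries

We try every $m\in\{1,\dots,n\}$ and keep the best schedule found. Runs that fail or exceed the polynomial time bound are abandoned. So we assume **$m=\mathrm{OPT}$** from now on. All constants in $O(\cdot)$ are absolute, and "compute" means in deterministic polynomial time.

### 2.1 Schedules

Intervals are half-open. A *placement* of $j$ is an interval of length $p_j$ inside $W_j$, and a *schedule* picks one placement for each job. The *load* of a family of intervals is the largest number of them with a common point. A family of load $L$ can be split greedily into $L$ families of disjoint intervals, so our goal is a schedule of load $O(m)$. Start times can be made integral by rounding them down.

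A *fractional schedule* gives each job a finitely supported probability distribution on its placements. Its load is the largest total mass of placements with a common point.

The *ratio* of $j$ is $|W_j|/p_j$. All jobs of ratio at least $2n$ fit on one machine. Indeed, insert them in order of nondecreasing processing time. Each earlier job forbids fewer than $2p_j$ integer start times for $j$, and more than $(2n-1)p_j$ are available. We remove these jobs.

Now the set $Y$ of all points $r_j+ip_j\in W_j$, with $i$ an integer, has polynomial size. Every placement contains a point of $Y$. We use the following observation.

> **(O)** Suppose each interval of a weighted family contains a point of a finite set $Y$, and each point of $Y$ carries weight at most $k$. If $y<y'$ are consecutive in $Y$, every interval meeting $[y,y')$ contains $y$ or $y'$. So these intervals have total weight at most $2k$, and the family has load at most $2k$.

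Our linear programs constrain only the mass of placements containing a point of $Y$, or containing one of the at most $n$ boxes defined below. For this purpose each job has only polynomially many distinguishable placements, so the programs have polynomial size. In particular, by (O), we can compute a **fractional schedule $x^*$ of load at most $2m$**. We also write $x^*$ for its restriction to any set of jobs.

### 2.2 Boxes

For $s\in\{0,1,2\}$ consider the grid of intervals
$$4^k\,[\,z+s/3,\ z+1+s/3\,),\qquad k,z\in\mathbb Z.$$
Since $4s/3\equiv s/3 \pmod 1$, the four quarters of a grid interval belong to the same grid. Thus each grid is laminar. The *core* of an interval is its middle half.

Given $j$, choose $k$ with $4^k/32<|W_j|\le 4^k/8$. Over the three grids, the midpoints of the intervals of length $4^k$ are spaced $4^k/3$ apart. As $1/6+1/16<1/4$, one of these intervals, $Q_j$, satisfies
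$$W_j\subseteq \operatorname{core}(Q_j),\qquad |W_j|\ge |Q_j|/32. \tag{1}$$
At the cost of a factor 3, we assume that all the $Q_j$ come from one grid.

We call the intervals $Q_j$ *boxes*. When we remove jobs, we keep their boxes unless stated otherwise.

Write $P\prec Q$ if $P\subseteq\operatorname{core}(Q)$, and $P\preceq Q$ if $P\prec Q$ or $P=Q$. A box strictly inside $Q$ is either inside $\operatorname{core}(Q)$ or disjoint from it. Consequently:

- Two boxes whose cores intersect are $\preceq$-comparable. In particular, $\preceq$ defines a forest.
- Every box contained in a placement of $j$ is $\prec Q_j$.

Let $J[Q]$ be the set of current jobs with $Q_j\preceq Q$. For $P\prec Q$, every optimal schedule of $J[Q]$ satisfies
$$\#\{\text{placements containing }P\}\ \le\ \mathrm{OPT}(J[Q])-\mathrm{OPT}(J[P]). \tag{2}$$
This is because some point of $P$ is covered by at least $\mathrm{OPT}(J[P])$ jobs of $J[P]$, and no placement of such a job contains $P$.

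### 2.3 Labels and tapered schedules

A *labeling* $\lambda$ assigns a positive integer to each box. We write $\lambda_j=\lambda(Q_j)$. The *floor* $f(I)$ of an interval $I$ is the largest label of a box contained in $I$, or 0 if there is none.

A labeling is *monotone* if $P\prec Q$ implies $\lambda(P)\le\lambda(Q)$. It is *closed* if this inequality holds whenever $P\subseteq Q$. The *closure* of $\lambda$ is the closed labeling $Q\mapsto\max_{P\subseteq Q}\lambda(P)$. Passing to the closure changes neither the floors nor the largest label.

For $\ell\ge1$, the *$\ell$-walls* are the inclusion-minimal boxes among those of label at least $\ell$. They are pairwise disjoint.

A fractional schedule is **$(c,k)$-tapered** if, for every point $t$ and every integer $\ell\ge0$,
$$\text{mass of the placements $I\ni t$ with $f(I)\ge\ell$}\ \le\ c\,(k-\ell)^+ .$$
Such a schedule uses no placement of floor $k$ or more. The property is preserved when jobs are deleted or $k$ is increased. We always take $c\ge1$.

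**Lemma 2.** *Suppose a fractional schedule has load at most $3\gamma k$, and for every box $P$ the placements containing $P$ have mass at most $\gamma(k-\lambda(P))^+$. Then it is $(3\gamma,k)$-tapered.*

*Proof.* The case $\ell=0$ is the load bound. Let $\ell\ge1$. An interval that contains $t$ and has floor at least $\ell$ contains some $\ell$-wall. It then contains one of at most three particular $\ell$-walls: the one containing $t$, the nearest one entirely to the left of $t$, or the nearest one entirely to its right. Each of these accounts for mass at most $\gamma(k-\ell)^+$. ∎

Call $\lambda$ **certified** if, for every box $Q$, the set $J[Q]$ has a $(3,\lambda(Q))$-tapered fractional schedule. The schedules for different boxes need not be consistent with each other. The closure of a certified labeling is certified.

**Lemma 3.** *For any subset of the jobs, with exactly their boxes, we can compute a closed certified labeling with labels at most $m$, together with the certifying schedules.*

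*Proof.* Process the forest bottom-up. Let $\lambda(Q)$ be the least positive integer $k$ for which $J[Q]$ has a fractional schedule such that

- each point of $Y$ carries mass at most $k$, and
- for each $P\prec Q$, the placements containing $P$ have mass at most $k-\lambda(P)$.

By induction and (2), the value $k=\mathrm{OPT}(J[Q])$ is feasible. So $\lambda(Q)\le\mathrm{OPT}(J[Q])\le m$. By (O) and Lemma 2, the schedule found is $(3,\lambda(Q))$-tapered. Finally, take the closure. ∎

## 3. From a certified labeling to slots

In this section we assume only that
$$W_j\subseteq\operatorname{core}(Q_j),\qquad |W_j|\ge|Q_j|/64,\qquad |W_j|\ge 2p_j. \tag{3}$$
Let $\lambda$ be a closed labeling with labels at most $D$.

A *slot* for $j$ is either a placement of $j$ or one of the two *overflow* intervals $[r_j-2p_j,\,r_j)$ and $[d_j,\,d_j+2p_j)$. We show that if $\lambda$ is certified, every job can be given a slot with total load $O(D)$.

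We need one geometric fact. An interval of length at least $|P|/16$ that meets $\operatorname{core}(P)$ has length at least $|P|/16$ inside $P$. In particular:

> **(G)** If $W_j$ meets $\operatorname{core}(P)$ and $\lambda(P)<\lambda_j$, then $W_j\cap P$ has length at least $|P|/16$ and floor at most $\lambda(P)$.

Indeed, the hypotheses force $P\prec Q_j$, so $|W_j|\ge|P|/16$. The bound on the floor holds because $\lambda$ is closed.

### 3.1 Rooms, options and bins

Fix a level $\ell\in\{1,\dots,D\}$. List the $\ell$-walls from left to right, adding one dummy wall to the left of all boxes and one to the right. An *$\ell$-room* is the convex hull of two consecutive walls. Each point lies in at most two $\ell$-rooms.

Every interval of floor less than $\ell$ that lies in a box also lies in an $\ell$-room. To see this, take the last wall that starts no later than the interval. The interval does not contain the next wall, so it ends before that wall does.

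An *option* of job $j$ is a pair $(\ell,Z)$, where $\ell\le\lambda_j$ and $Z$ is an $\ell$-room, such that $A=Z\cap W_j$ has length at least $p_j$. For each option we fix an endpoint $e$ of $Z$ as follows, and let $g$ be the distance from $e$ to the far end of $A$.

- If $W_j\not\subseteq Z$, let $e$ be an endpoint shared by $A$ and $Z$. Then $g=|A|$.
- Suppose $W_j\subseteq Z$. The box $Q_j$ meets $Z$, and it contains an $\ell$-wall because $\ell\le\lambda_j$. So some endpoint $e$ of $Z$ lies in $Q_j$ or on its boundary. Then $g\le|Q_j|\le64|A|$.

The *bin* of the option is $(\ell,Z,e,b)$, where $b$ is the power of two with $b/2<g\le b$. We call $b$ the *size* of the bin. For every option in this bin,
$$A\text{ lies in the interval of length $b$ extending from $e$ towards $Z$,}\quad\text{and}\quad |A|>b/128. \tag{4}$$

**Lemma 4.** *Suppose some jobs each choose an option, and every bin of size $b$ receives total processing time $O(b)$. Then we can compute slots for these jobs with load $O(D)$. Every job with $p_j\le|A|/2$ receives a placement.*

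*Proof.* First note that jobs with windows of length at least $w$ and total processing time $O(w)$ can be scheduled with load $O(1)$. Only $O(1)$ of them are longer than $w/4$, and we place those arbitrarily. Each other job picks a cell, inside its window, of a fixed partition of the line into cells of length $w/2$. Within a cell, greedy packing fills all machines but one to at least $w/4$, so $O(1)$ machines suffice.

It is enough to obtain load $O(1)$ inside $Z$ for each fixed triple $(\ell,Z,e)$. We measure distances from $e$.

*Jobs with $p_j\le|A|/2$.* Restrict each such job to the half of $A$ farther from $e$. This half has length more than $b/256$ and lies at distances between $b/4$ and $b$. By the first paragraph, each bin needs load $O(1)$. Each point is in the distance range of only $O(1)$ bins.

*Jobs with $p_j>|A|/2$.* By (3) we have $A\ne W_j$. Hence $g=|A|$ and $p_j>b/4$, so each bin has $O(1)$ such jobs.

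If $g>|Z|/3$, place the job anywhere in $A$. This case involves at most three values of $b$.

Otherwise the far end of $A$ is an endpoint of $W_j$. Give $j$ the overflow slot at that endpoint. It lies at distances from $g$ to $g+2p_j\le3g$, and hence inside $Z$, at distances between $b/2$ and $3b$. Again each point is in the range of only $O(1)$ bins. ∎

### 3.2 A Hall condition

**Lemma 5.** *If $\lambda$ is certified, we can compute slots for all jobs with load $O(D)$.*

*Proof.* Let $U_\ell(j)$ be the union of all placements of $j$ with floor less than $\ell$. For a set $S$ of jobs, put
$$U_\ell(S)=\bigcup_{j\in S}U_\ell(j),\qquad S_\ell=\{j\in S:\lambda_j\ge\ell\},\qquad p(S)=\sum_{j\in S}p_j .$$
Writing $|\cdot|$ for Lebesgue measure, we claim that every $S$ satisfies
$$p(S)\le 51\sum_{\ell=1}^{D}|U_\ell(S_\ell)|. \tag{5}$$

Call $j$ and $j'$ *adjacent* if $U_\ell(j)\cap U_\ell(j')\neq\emptyset$ for some $\ell\le\min(\lambda_j,\lambda_{j'})$. Both sides of (5) are additive over connected components, so we may assume that $S$ is connected.

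The boxes of adjacent jobs have intersecting cores. Hence every connected set of jobs has a *top box*: the box of one of its jobs that is $\succeq$ the boxes of all the others. Let $Q$ be the top box of $S$, and let $k=\lambda(Q)$.

Restrict the $(3,k)$-tapered schedule of $J[Q]$ to $S$. Consider a point $t$ that it covers, and let $\varphi$ be the least floor of a placement through $t$ in its support. The mass at $t$ is at most $3(k-\varphi)$. Moreover, $t\in U_\ell(S)$ for each $\ell$ with $\varphi<\ell\le k$. Integrating over $t$ gives
$$p(S)\le3\sum_{\ell=1}^{k}|U_\ell(S)|.$$
So (5) follows once we show that
$$|U_\ell(S)|\le17\,|U_\ell(S_\ell)|\qquad\text{for every }\ell\le k. \tag{6}$$

Let $S'$ be a connected component of $S\setminus S_\ell$, and let $P$ be its top box. Then $\lambda(P)<\ell$, and all windows of $S'$ lie in $\operatorname{core}(P)$. Since $S$ is connected and $S_\ell\neq\emptyset$, some $j'\in S_\ell$ is adjacent to a job of $S'$. Thus $j'$ has a placement $I$ of floor less than $\ell$ that meets $\operatorname{core}(P)$. There are two cases.

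- If $p_{j'}\ge|P|/16$, then $|I\cap P|\ge|P|/16$.
- If $p_{j'}<|P|/16$, then by (G) the interval $W_{j'}\cap P$ has length at least $|P|/16$ and is a union of placements of $j'$ of floor less than $\ell$.

In both cases $|U_\ell(S_\ell)\cap P|\ge|P|/16$. As $S'$ varies, the inclusion-maximal boxes among these $P$ are disjoint and cover $U_\ell(S\setminus S_\ell)$. Therefore $|U_\ell(S\setminus S_\ell)|\le16|U_\ell(S_\ell)|$. This proves (6), and hence (5).

Allow each job in the bins of its options. The set $U_\ell(S_\ell)$ is covered by the intervals $A$ of the level-$\ell$ options of $S$. By (4) and (5), $p(S)$ is therefore at most 51 times the total size of the bins in which some job of $S$ is allowed.

By the max-flow min-cut theorem, there is a fractional assignment giving each bin of size $b$ volume at most $51b$. A job allowed in such a bin has $p_j\le b$. So assignment rounding gives an integral assignment with volumes at most $52b$. Now apply Lemma 4. ∎

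## 4. An additive rounding theorem

We return to assumption (1). Given a labeling $\mu$, call a placement of $j$ *blocked* if its floor under $\mu$ is at least $\mu_j$.

**Theorem 6.** *Let $x$ be a fractional schedule of load at most $L$, and let $\mu$ be any labeling with labels at most $D$. Suppose that for each job there are two points such that each of its blocked placements in the support of $x$ contains one of them. Then from $x$ and $\mu$ we can compute a schedule of load $O(L+D)$.*

*Proof.* Call $j$ *concentrated* if some point $t$ carries mass at least $1/8$ from the placements of $j$. For such a job, order its placements through $t$ by start time and choose a weighted median $I$. A point of $I$ to the left of $t$ lies in all of these placements that start no later than $I$. Any other point of $I$ lies in all those that start no earlier. So every point of $I$ carries mass at least $1/16$ from $j$. Hence the chosen placements of all concentrated jobs have load at most $16L$. We remove these jobs.

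Let $j$ be a remaining job. Integrating its mass over $W_j$ gives $p_j<|W_j|/8$. Shrink its window to
$$W_j'=[r_j+p_j,\ d_j-p_j).$$
The shrunken windows satisfy (3).

Delete from $x$ the placements of $j$ that are blocked or not contained in $W'_j$. The blocked ones have mass less than $2/8$. Those starting before $r_j+p_j$ pairwise intersect, so they share a point and have mass less than $1/8$. The same holds for those ending after $d_j-p_j$. After rescaling, we get a fractional schedule $x'$ for the shrunken windows. It has load at most $2L$ and no blocked placements.

Replace $\mu$ by its closure, which creates no blocked placements. Let $H(Q)$ be the load of $x'$ restricted to $J[Q]$, and define
$$\lambda(Q)=\mu(Q)+\lceil H(Q)\rceil .$$

We check that $\lambda$ is certified for the shrunken instance. Restrict $x'$ to $J[Q]$. Its load is at most $\lambda(Q)$. Let $P\prec Q$, and note that $\lambda(P)\le\lambda(Q)$.

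- If $\mu(P)=\mu(Q)$, any placement containing $P$ would be blocked, so such placements have mass zero.
- If $\mu(P)<\mu(Q)$, the argument for (2) bounds their mass by $H(Q)-H(P)$. This is at most $\lceil H(Q)\rceil-\lceil H(P)\rceil+1\le\lambda(Q)-\lambda(P)$.

By Lemma 2, the restriction is $(3,\lambda(Q))$-tapered.

Apply Lemma 5 to the shrunken instance and the closure of $\lambda$. It returns slots of load $O(L+D)$. Every overflow slot of $W_j'$ contains a placement of $j$ in the original window $W_j$. So these slots give the required schedule. ∎

Let $n_Q$ denote the number of boxes $P\preceq Q$.

**Corollary 7.** *We can compute a schedule of load $O(m+\log n)$.*

*Proof.* Use $x^*$ and $\mu(Q)=1+\lfloor\log_2n_Q\rfloor$. The boxes $P\prec Q$ with $\mu(P)=\mu(Q)$ form a chain, since two incomparable ones would have disjoint sets of descendants and force $\mu(Q)$ to be larger. Every blocked placement of a job with box $Q$ contains the smallest box of this chain. Apply Theorem 6. ∎

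## 5. Gluing local schedules

Let $\lambda$ be a monotone labeling with labels at most $D$. The *root* of a box $Q$ is the largest box $R\succeq Q$ with $\lambda(R)=\lambda(Q)$. The boxes with a given root form a *piece*, which is a subtree of the forest. The jobs of a piece are those whose boxes belong to it. Distinct roots with the same label have disjoint cores.

Fix $\theta\in(0,1)$. A box $Q$ with root $R$ is *upper* if $|Q|\ge\theta|R|$, and *lower* otherwise. Boxes of equal label in a $\prec$-chain have the same root and different lengths. Hence
$$\text{a $\prec$-chain contains at most }D\,(1+\log_4(1/\theta))\text{ upper boxes.} \tag{7}$$

**Lemma 8.** *Suppose that*

*(a) for each piece, of label $a$ say, we are given a $(c,a)$-tapered fractional schedule of its jobs;*

*(b) whenever $W_j$ meets the core of a root $R$ with $\lambda(R)<\lambda_j$, we have $p_j\ge\theta|R|$.*

*Then we can compute a schedule of load $O(cD+m)$ for all jobs with lower boxes.*

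*Proof.* For a lower box $Q$, let $T(Q)$ be the largest lower box of the same piece that contains $Q$. Among the inclusion-minimal boxes of this piece that lie in $T(Q)$, let $V^-$ be the leftmost and $V^+$ the rightmost.

Call $Q$ an *edge box* if it contains $V^-$ or $V^+$, and an *inner box* otherwise. An inner box contains some other minimal box of the piece. By laminarity, it lies entirely between $V^-$ and $V^+$.

*Jobs with edge boxes.* Keep only the edge boxes, with their labels. A blocked placement of $j$ then contains an edge box $P\prec Q_j$ with $\lambda(P)\ge\lambda_j$. By monotonicity, $P$ is in the piece of $Q_j$, and so $T(P)=T(Q_j)$. The placement therefore contains one of the two boxes $V^-,V^+$ associated with $T(Q_j)$. Theorem 6, applied to $x^*$, schedules these jobs with load $O(m+D)$.

*Jobs with inner boxes.* Now use all boxes again. Let $x$ be the union of the schedules in (a), restricted to the jobs with inner boxes. We show that $x$ has load at most $cD$.

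Fix a point $t$. Let $a_1<\dots<a_s$ be the labels of the jobs that put positive mass on $t$, and set $a_0=0$. All such jobs of label $a_i$ belong to one piece.

We claim that every placement $I\ni t$ of a job of label $a_i$ has floor at least $a_{i-1}$. This is trivial for $i=1$. For $i>1$, the point $t$ lies in an inner box $Q$ of label $a_{i-1}$. Its root $R$ satisfies $Q\prec R$, so (b) gives
$$|I|\ge\theta|R|>|T(Q)|.$$
Thus $I$ contains both a point of $Q$ and a point outside $T(Q)$. It must contain $V^-$ or $V^+$, and both have label $a_{i-1}$. This proves the claim.

By (a), the jobs of label $a_i$ therefore put mass at most $c(a_i-a_{i-1})$ on $t$. These bounds sum to at most $cD$. Also by (a), $x$ has no blocked placements under $\lambda$. Theorem 6 gives a schedule of load $O(cD)$. ∎

For the rest of the paper, let $\rho$ be the least power of 4 with $\rho\ge\max(4,\sqrt m)$. Then $\rho\le4\sqrt m$.

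## 6. Jobs of large ratio

**Proposition 9.** *We can compute a schedule of load $O(m)$ for the jobs of ratio at least $\rho$.*

*Proof.* Let $\lambda$ be the labeling of Lemma 3 for these jobs. We schedule them in four steps, each with load $O(m)$.

**Step 1: passing on slots.** Lemma 5 gives slots of load $L=O(m)$. Jobs whose slots are placements are done.

Color the overflow slots with $L$ colors so that slots of the same color are disjoint. Group their owners by color, by the side of the window on which the slot lies, and by *size class* $\lfloor\log_2p_j\rfloor$.

Consider a group $j_1,j_2,\dots$ with slots on the right, listed in time order. The slot of $j_{i-1}$ starts at $d_{j_{i-1}}$, ends no later than $d_{j_i}$, and has length $2p_{j_{i-1}}>p_{j_i}$. If $r_{j_i}\le d_{j_{i-1}}$, this slot lies inside $W_{j_i}$, and we schedule $j_i$ in it.

Each unscheduled job of the group is released after the deadlines of all its predecessors. So the unscheduled jobs of the group have disjoint windows. Groups with slots on the left are symmetric. With $M=2L$, the remaining jobs satisfy:
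$$\text{each point lies in at most $M$ windows of any one size class.} \tag{8}$$

**Step 2: jobs with a long option.** Let every remaining job that has an option with $|A|\ge Mp_j$ choose such an option. By (4) and (8), a bin of size $b$ receives at most $128M$ jobs from each size class. All of them have $p_j\le b/M$. Their total processing time is therefore at most
$$128M\sum_{i\,:\,2^i\le b/M}2^{i+1}\le512\,b .$$
Since $M\ge2$, Lemma 4 gives these jobs placements, with load $O(m)$.

**Step 3: lower boxes.** Let $\theta=1/(16M)$. We check condition (b) of Lemma 8 for the jobs that still remain.

Suppose $W_j$ meets $\operatorname{core}(R)$ and $\lambda(R)<\lambda_j$. By (G), the interval $W_j\cap R$ has length at least $|R|/16$ and lies in a $\lambda_j$-room. If $p_j<\theta|R|$, this room gives an option with $|A|\ge Mp_j$, and $j$ was scheduled in Step 2. So (b) holds.

Condition (a) holds with $c=3$, by restricting the certifying schedule of each root. Lemma 8 schedules all remaining jobs with lower boxes.

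**Step 4: upper boxes.** Keep only the upper boxes. For an upper box $Q$ with root $R$, define
$$\mu(Q)=(K+1)\lambda(Q)-\big\lfloor\log_\rho(|R|/|Q|)\big\rfloor,\qquad\text{where } K=\lfloor\log_\rho(16M)\rfloor .$$
The subtracted term lies between 0 and $K$. Since $M=O(m)$ and $\rho\ge\max(4,\sqrt m)$, we have $K=O(1)$. So $\mu$ is a labeling with labels $O(m)$.

Suppose a placement of $j$ contains an upper box $P$. Then $P\prec Q_j$. If $\lambda(P)<\lambda_j$, then $\mu(P)<\mu_j$. Otherwise $P$ and $Q_j$ have the same root, and $|P|\le p_j\le|Q_j|/\rho$ again gives $\mu(P)<\mu_j$. So no placement is blocked under $\mu$. Theorem 6, applied to $x^*$, schedules the last jobs. ∎

## 7. Jobs of small ratio

**Proposition 10.** *If $m\le\log_2n$, we can compute a schedule of load $O(m)$ for the jobs of ratio less than $\rho$.*

This section proves the proposition. Put
$$\theta=\frac1{32\rho},\qquad \delta=\lceil\log_2(m+1)\rceil,\qquad q=\lceil n^{\delta/m}\rceil .$$
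Then $1\le\delta\le m$ and $1+\log_4(1/\theta)=O(\delta)$. Since $m\le\log_2n$, we also have $q\ge2^\delta>m$.

By (1), each of these jobs satisfies
$$p_j>\theta|Q_j|. \tag{9}$$
So condition (b) of Lemma 8 holds for every monotone labeling, because its hypothesis forces $R\prec Q_j$.

By (7), gluing with $D$ labels leaves a forest of height $O(D\delta)$. We will therefore construct a labeling with only $O(m/\delta)$ labels and spend $O(\delta)$ machines on each label.

### 7.1 Bounding the height

First apply Lemma 3, and then Lemma 8 with $c=3$. This schedules the jobs with lower boxes with load $O(m)$. Keep only the remaining jobs and their boxes, and discard the labeling.

Let $h(Q)$ be the number of boxes in a longest $\prec$-chain with largest element $Q$. By (7), $h(Q)=O(m\delta)$. With $n_Q$ counted in the new forest, define
$$\beta(Q)=\lfloor h(Q)/\delta^2\rfloor+\lfloor\log_qn_Q\rfloor .$$
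Both terms are monotone, and $\beta(Q)=O(m/\delta)$.

### 7.2 A coarse labeling

We compute, bottom-up, monotone integers $\kappa(Q)\ge0$ satisfying
$$\mathrm{OPT}(J[Q])\ge\delta\,\kappa(Q), \tag{10}$$
and we set $\lambda(Q)=1+\beta(Q)+\kappa(Q)$. All labels are then at most some $D=O(m/\delta)$.

Suppose all boxes $P\prec Q$ have been processed. Let $k_0$ be the largest of their $\kappa$-values, or 0 if there are none. Consider a candidate value $k$ for $\kappa(Q)$, with $k_0\le k\le m/\delta$. Give $Q$ the tentative label $a=1+\beta(Q)+k$, and let
$$\Pi=\{P\preceq Q:\lambda(P)=a\}.$$

The set $\Pi$ is a subtree rooted at $Q$, and both terms of $\beta$ are constant on it. So its chains have at most $\delta^2$ boxes. Its leaves $P$ have disjoint sets of descendants and satisfy $n_P>n_Q/q$, so there are fewer than $q$ of them. Hence $|\Pi|\le q\delta^2$.

A placement $I$ of a job of $\Pi$ has floor at most $a$, and this floor depends only on labels that are already final. Define the *grade* of $I$ to be the integer $i\ge0$ with
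$$2^i\le a+1-f(I)<2^{i+1}.$$
There are $O(\delta)$ possible grades. For each of them put $u_i=6\delta\,2^i$, and note that $u_i=O(m)$.

**Lemma 11.** *In polynomial time we can either conclude correctly that $\mathrm{OPT}(J[Q])>\delta(k+1)$, or find a schedule of the jobs of $\Pi$ in which, for every $i$, the placements of grade $i$ have load at most $4u_i$.*

*Proof.* Assume that $\mathrm{OPT}(J[Q])\le\delta(k+1)$. We show that a solution with a short description exists, and then search for one.

*A reference schedule.* Take an optimal schedule of $J[Q]$. Its load is at most $\delta(a+1)$. By (2) and (10), the number of its placements containing a box $P\prec Q$ is at most
$$\delta\,(k+1-\kappa(P))\le\delta\,(a+1-\lambda(P)).$$
By Lemma 2, the schedule is $(3\delta,a+1)$-tapered. Placements of grade $i$ have floor at least $\max(0,\,a+1-2^{i+1})$, so their load is at most $u_i$. Restrict this schedule to the jobs of $\Pi$.

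*Rounding placements to slots.* Cut each box of $\Pi$ into $32\rho$ equal parts, and call the endpoints of these parts the *anchors* of the box. They include the endpoints of its core. By (9), every placement of $j$ contains an anchor of $Q_j$. Let $X$ be the set of all anchors, so $|X|=O(\rho q\delta^2)$.

We enlarge the reference placements twice. Each enlarged interval keeps the grade of the original placement as a tag.

First, extend each placement outwards to the nearest points of $X$. By (O), applied to $X$, the load of grade $i$ becomes at most $2u_i$.

Second, let each job pick an anchor of its own box inside its original placement. Group the jobs by box, chosen anchor and grade. A group of grade $i$ has at most $u_i$ members, since their original placements share a point.

Within a group, sort the left endpoints in increasing order and replace the $s$-th by the $2^{\lfloor\log_2s\rfloor}$-th. Independently, sort the right endpoints in decreasing order and do the same. This only enlarges intervals.

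Whether an interval of the group covers a point to the left of the anchor depends only on its left endpoint. If $v$ intervals covered that point before, then at most $2v$ cover it now. The same holds to the right of the anchor. So the load of grade $i$ is now at most $4u_i$. Moreover, each group has only $O(\delta^2)$ distinct intervals, all inside the core of its box.

*Menus.* A *menu* for $P\in\Pi$ is a multiset of pairs $(I,i)$, where $i$ is a grade and $I\subseteq\operatorname{core}(P)$ has its endpoints in $X$. We require the following.

- There are at most $\sigma$ distinct pairs, each with multiplicity at most $\max_iu_i$. Here $\sigma=O(\rho\delta^3)$ is the bound given by $O(\rho\delta)$ groups with $O(\delta^2)$ intervals each.
- The jobs with box $P$ can be matched to distinct members of the multiset, where $j$ may be matched to $(I,i)$ if $I$ contains a grade-$i$ placement of $j$.

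The second condition is a bipartite matching problem. Its edges can be computed in polynomial time, because the floor of a placement is a piecewise constant function of its start time with $O(n)$ pieces.

Call a choice of one menu for each box of $\Pi$ *feasible* if, for every $i$, all intervals tagged $i$ together have load at most $4u_i$. We have shown that a feasible choice exists. Conversely, the matchings turn any feasible choice into a schedule as in the lemma.

*The search.* The boxes of $\Pi$ whose cores contain a given point lie on one path from $Q$. So a choice is feasible if and only if its restriction to each such path satisfies the load bounds.

We use dynamic programming on $\Pi$. A state consists of a box $P$ and menus for its proper ancestors in $\Pi$. The state is *good* if there is a menu for $P$ that, together with the ancestors' menus, satisfies the load bounds and makes the states of all children of $P$ good. A feasible choice exists if and only if the state of $Q$ is good, and in that case backtracking finds one. Otherwise our assumption on $\mathrm{OPT}(J[Q])$ was false.

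It remains to count states. The quantities $\rho$, $\delta$ and $u_i$ are $O(m)$, and $m<q$. So each box has $q^{O(\sigma)}$ menus. A path has at most $\delta^2$ boxes, so the number of states and transitions is
$$q^{O(\sigma\delta^2)}=n^{O(\rho\delta^6/m)}=n^{O(1)}.$$
The last equality holds because $\rho\delta^6=O(\sqrt m\,\log^6(m+1))=O(m)$. ∎

Run Lemma 11 for $k=k_0,k_0+1,\dots$, and let $\kappa(Q)$ be the first value for which it returns a schedule. A failure at $k$ shows that $\delta(k+1)<\mathrm{OPT}(J[Q])\le m$. So the process stays within the range $k\le m/\delta$ and terminates.

Inequality (10) is inherited from the descendants if $\kappa(Q)=k_0$. Otherwise it follows from the last failure. This completes the construction of $\lambda$.

### 7.3 Combining the pieces

For each root $R$ of $\lambda$, the piece of $R$ is exactly the set $\Pi$ from the successful run at $R$. So Lemma 11 has given us a schedule for every piece.

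The jobs placed with grade 0 keep their placements. They have load at most $24\delta$ in each piece, and each point lies in the cores of at most $D$ roots. Their total load is therefore at most $24\delta D=O(m)$.

In a piece of label $a$, all other placements have floor at most $a-1$. Let $0\le\ell\le a-1$. A placement of floor at least $\ell$ has a grade $i$ with $2^i\le a+1-\ell\le2(a-\ell)$. So the load of such placements is at most
$$\sum_{i\ge0\,:\,2^i\le2(a-\ell)}24\delta\,2^i\ \le\ 96\,\delta\,(a-\ell).$$
Thus the remaining schedule of the piece is $(96\delta,a)$-tapered. Lemma 8 schedules the remaining jobs with lower boxes with load $O(\delta D+m)=O(m)$.

Finally, keep only the upper boxes. By (7), they form a forest of height $O(D\delta)=O(m)$. Label each box by its height in this forest. A placement of $j$ contains only boxes $\prec Q_j$, so no placement is blocked. Theorem 6, applied to $x^*$, schedules the last jobs with load $O(m)$. This proves Proposition 10. ∎

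## 8. Proof of Theorem 1

Section 2 uses one machine for the jobs of ratio at least $2n$ and splits the other jobs among three grids. Consider the jobs of one grid.

If $m>\log_2n$, Corollary 7 schedules them with load $O(m)$. Otherwise, Proposition 9 schedules those of ratio at least $\rho$ and Proposition 10 schedules the rest, each with load $O(m)$.

All steps are deterministic and take polynomial time. The union of the schedules uses $O(m)=O(\mathrm{OPT})$ machines. ∎
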